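\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem*{iconj}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sV}{\mathsf{V}}
\DeclareMathOperator{\End}{End}
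\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Fr}{\mathrm{Fr}}

\begin{document}

\title[Foliations of abelian type]{The Ekedahl--Shepherd-Barron--Taylor conjecture for foliations of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ekedahl, Shepherd-Barron and Taylor conjectured that a foliation on a complex variety has algebraic leaves if its reduction mod $p$ is closed under $p$th powers for almost all $p$. We prove this for the foliations, of any rank and codimension, along which an algebraic subbundle of a tensor construction on the de Rham cohomology of an abelian scheme is horizontal. For these a set of primes of density one suffices, and we show that no smaller density would. We deduce the conjecture for all codimension one foliations with pseudo-effective conormal bundle on projective manifolds.
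\end{abstract}

\maketitle

\section{Introduction}

\subsection{The non-linear $p$-curvature conjecture}
In characteristic $p$, the $p$th power of a vector field is again a vector field, and a foliation stable under this operation is called \emph{$p$-closed}. The foliation by the fibres of a rational map always has this property. Ekedahl, Shepherd-Barron and Taylor~\cite{EST} proposed the following converse (see also Bost~\cite{Bo}, and \S\ref{ss:conv} for the terminology).

\begin{iconj}
A foliation on a smooth complex variety which is $p$-closed for almost all $p$ is algebraically integrable.
\end{iconj}

For the horizontal foliation of a flat bundle, this is the $p$-curvature conjecture of Grothendieck. Katz~\cite{K2} proved the latter for Gauss--Manin connections and certain of their factors, by expressing the $p$-curvature in terms of the Kodaira--Spencer map. Andr\'e~\cite{A2} extended the method to more general factors, including those that come from abelian schemes. In the non-linear setting, Bost~\cite{Bo} proved the conjecture for invariant foliations on algebraic groups over number fields, and Lam and Litt~\cite{LL} have obtained related results for isomonodromy equations.

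Hilbert modular varieties have served as a test case from the outset. Their tautological foliations have transcendental leaves, but are $p$-closed whenever $p$ splits completely in the totally real field. It was shown in~\cite{EST} for surfaces, and by Goren and de Shalit~\cite{GdS} in general, that the obstruction to $p$-closedness at the other primes is given by partial Hasse invariants. That computation does not decide the conjecture for the foliations induced on a subvariety. An induced foliation can be $p$-closed when the ambient one is not, and it can have algebraic leaves.

The aim of this paper is to prove the conjecture for a class which contains all these induced foliations, together with their analogues for any family of abelian varieties. We do not prove it in general; in particular we obtain no new case of Grothendieck's linear conjecture.

\subsection{Foliations of abelian type}
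Let $A$ be an abelian scheme over a smooth complex variety $U$, and let $H$ be its first de Rham cohomology, with the Gauss--Manin connection $\nabla$. Let $W$ be \emph{any} algebraic subbundle of a direct sum of tensor products of copies of $H$ and its dual. The vector fields $\partial$ such that $\nabla_\partial W\subset W$ form a foliation $\cF_W$, whose first integrals are in general transcendental, being built from the periods of $A$. We say that a foliation is of \emph{abelian type} if it takes this form after a generically finite pull-back. Our main result is the following (see Theorem~\ref{thm:main}):

\begin{ithm}\label{A}
A foliation of abelian type which is $p$-closed for a set of primes $p$ of density one is algebraically integrable.
\end{ithm}

One cannot apply the theorems of Katz and Andr\'e to the leaves, since these are not yet known to be algebraic. Instead we show in \S\ref{s:fol} that $p$-closedness forces the $p$-curvature of an auxiliary flat bundle to be scalar in the directions of the foliation. This step uses only the horizontality of the $p$-curvature, so we never need to know that a Hasse invariant is non-zero. In \S\ref{s:GM} we decompose the $p$-curvature and the Kodaira--Spencer map according to the simple factors of the monodromy group, and compare the components one tangent vector at a time. The idea that Frobenius permutes the factors, so that the Chebotarev Density Theorem reaches all their conjugates, is that of Katz and Andr\'e. We conclude in \S\ref{s:main} that the leaves lie in the fibres of the period map of an \emph{integral} variation of Hodge structure, and these fibres are algebraic.

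\subsection{Codimension one, and sets of primes of smaller density}
In \S\ref{s:one} we combine Theorem~\ref{A} with Bost's theorem and a structure theorem of Touzet~\cite{T}. This gives a statement which makes no reference to abelian schemes (see Theorem~\ref{thm:psef}):

\begin{ithm}\label{B}
The conjecture holds for every codimension one foliation with pseudo-effective conormal bundle on a smooth complex projective variety.
\end{ithm}

There is no restriction here on the dimension or on the singularities of the foliation. We also treat the transversely projective foliations that come neither from closed forms nor from Riccati equations (Corollary~\ref{cor:proj}).

The Hilbert modular surfaces of~\cite{EST} show that a set of primes of density $1/2$ is not enough in the conjecture. We show in \S\ref{s:ex} that the density in Theorem~\ref{A} is optimal, already for surfaces (see Theorem~\ref{thm:ex}):

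\begin{ithm}\label{C}
Let $a$ be an integer prime to $N$, with $a\not\equiv\pm1 \bmod N$. There is a non-singular foliation of abelian type on a smooth projective surface which has no algebraic leaf, and which, for large $p$, is $p$-closed if and only if $p\not\equiv\pm a \bmod N$.
\end{ithm}

\section{Foliations and reduction mod $p$}\label{s:fol}

This section fixes terminology and gives the criterion for $p$-closedness on which the rest of the paper depends.

\subsection{Conventions}\label{ss:conv}
Varieties are irreducible, $\Qb$ is a subfield of $\C$, and density means Dirichlet density. A \emph{foliation} on a smooth variety $X$ is a saturated subsheaf $\cF\subset T_X$ closed under the Lie bracket. Over $\C$, a leaf is \emph{algebraic} if it has the same dimension as its Zariski closure. We call $\cF$ \emph{algebraically integrable} if all its leaves in some dense Zariski open subset are algebraic.

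Let $\cP$ be a set of primes. A foliation $\cF$ on a complex variety $X$ is \emph{$p$-closed for $p\in\cP$} if $(X,\cF)$ has a model over a finitely generated ring $R\subset\C$ whose fibre is $p$-closed at every closed point of residue characteristic $p\in\cP$. We are free to enlarge $R$, so removing finitely many primes from $\cP$ has no effect. When $\cP$ consists of all primes, we say that $\cF$ is $p$-closed for \emph{almost all} $p$.

Derivations lift uniquely along \'etale maps, compatibly with $p$th powers. Both $p$-closedness and algebraic integrability are therefore unaffected by pull-back along a dominant generically finite map of smooth complex varieties.

\subsection{The foliation attached to a subbundle}
Let $(V,\nabla)$ be a flat bundle on a smooth variety $U$, and let $W\subset V$ be a subbundle. We write $\cF_W$ for the kernel of the second fundamental form
$$T_U\longrightarrow \Hom(W,V/W),\qquad \partial\longmapsto (w\mapsto \nabla_\partial w \bmod W).$$
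It is a foliation because $\nabla$ is integrable. Over $\C$, a local flat trivialisation of $V$ turns $W$ into a map to a Grassmannian, and $\cF_W$ is the kernel of its differential. Since the Pl\"ucker map is an immersion, we have $\cF_W=\cF_{\wedge^rW}$, where $r$ is the rank of $W$ and $\wedge^rW\subset V^{\otimes r}$. We also have $\cF_{W\oplus W'}=\cF_W\cap\cF_{W'}$ for $W\oplus W'\subset V\oplus V'$.

\begin{definition}
Let $A\to U$ be an abelian scheme and let $H=H^1_{\mathrm{dR}}(A/U)$. A \emph{tensor bundle} of $A$ is a finite direct sum of flat bundles $H^{\otimes a}\otimes (H^\vee)^{\otimes b}$ with $a,b\ge0$. A foliation on a smooth complex variety $X$ is of \emph{abelian type} if its pull-back along some dominant generically finite map $U\to X$ is $\cF_W$, for a subbundle $W$ of a tensor bundle of an abelian scheme over $U$.
\end{definition}

Tensor bundles have regular singularities. By~\cite{D1}, their analytic flat subbundles and flat sections are thus algebraic, and a flat subbundle with finite monodromy becomes algebraically trivial on a finite \'etale cover.

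\subsection{A criterion for $p$-closedness}
In characteristic $p$, the $p$-curvature of $(V,\nabla)$ is $\psi_V(\partial)=\nabla_\partial^p-\nabla_{\partial^p}$. By~\cite[\S5]{K1}, this is a \emph{horizontal} linear endomorphism of $V$, depending $p$-linearly on $\partial$. It is functorial in $V$, and $\psi_{\End V}(\partial)=[\psi_V(\partial),\,\cdot\,]$.

\begin{lemma}\label{lem:crit}
Let $K$ be the function field of a variety over a perfect field of characteristic $p$. Let $V$ be a $K$-vector space of dimension less than $p$ with an integrable connection, and let $W\subset V$ be a line contained in no proper $\nabla$-stable subspace. Then $\cF_W$ is $p$-closed if and only if $\psi_V(\partial)$ is scalar for all $\partial\in\cF_W$.
\end{lemma}

\begin{proof}
Let $\partial\in\cF_W$. Since $\nabla_\partial^p$ preserves $W$, we have $\partial^p\in\cF_W$ if and only if $\psi_V(\partial)$ preserves $W$. This certainly holds if $\psi_V(\partial)$ is scalar.

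Suppose conversely that $\psi_V(\partial)$ acts on $W$ by some $\lambda\in K$. As $\psi_V(\partial)$ is horizontal, the coefficients of its characteristic polynomial are killed by all derivations, so they lie in $K^p$. Thus $\lambda$ has degree less than $p$ over $K^p$. It is also purely inseparable over $K^p$, so $\lambda\in K^p$. It follows that $\psi_V(\partial)-\lambda$ is horizontal. Its kernel is $\nabla$-stable and contains $W$, and hence equals $V$.
\end{proof}

\section{The Gauss--Manin connection of an abelian scheme}\label{s:GM}

We next compare the $p$-curvature with the Kodaira--Spencer map, factor by factor. For an abelian scheme $A\to U$, let $\omega\subset H$ be the Hodge subbundle and let $\Fil^0\subset \End H$ be its stabiliser. The Kodaira--Spencer map is the second fundamental form
$$\theta:T_U\longrightarrow \Hom(\omega,H/\omega)=(\End H)/\Fil^0.$$

\subsection{Katz's formula}
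Suppose that $U$ is smooth over a perfect field of characteristic $p$, with absolute Frobenius $\Fr$. Frobenius and Verschiebung induce horizontal maps $\sF:\Fr^*H\to H$ and $\sV:H\to\Fr^*H$, with
$$\ker\sF=\operatorname{im}\sV=\Fr^*\omega,\qquad \ker\sV=\operatorname{im}\sF.$$
For $x\in\End H$, put $\Phi(x)=\sF\circ\Fr^*x\circ\sV$. Then $\Phi(x)^2=0$, and $\Phi(x)=0$ if and only if $x\in\Fil^0$. The same holds on each closed fibre of $\End H$. The following is a case of~\cite[Thm.~3.2]{K2}, and we recall the short proof.

\begin{lemma}\label{lem:katz}
We have $\psi_H(\partial)=-\Phi(\theta(\partial))$.
\end{lemma}

\begin{proof}
Both sides are $p$-linear in $\partial$. We may therefore work on a completed local ring $\kappa[[t_1,\dots,t_n]]$ and take $\partial=\partial/\partial t_i$, so that $\partial^p=0$. Evaluate the Dieudonn\'e crystal of $A$ on $\Lambda[[t_1,\dots,t_n]]$, where $\Lambda$ is the Witt ring of $\kappa$, with the Frobenius lift $\phi(t_j)=t_j^p$.

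If $w$ lifts a section of $\omega$, then $\sF(\phi^*w)=pw'$ for some $w'$, and $\sV w'=\phi^*w$. The horizontality of $\sF$ gives
$$\nabla_\partial w'=t_i^{p-1}\,\sF(\phi^*\nabla_\partial w).$$
Modulo $p$ the sections $\sF(\phi^*y)$ are horizontal, so
$$\psi_H(\partial)w'=(p-1)!\,\sF(\phi^*\nabla_\partial w)=-\Phi(\theta(\partial))w'.$$
Both sides of the formula vanish on $\operatorname{im}\sF$, which together with the $w'$ generates $H$.
\end{proof}

\subsection{Simple factors of the monodromy group}\label{ss:factors}
Now suppose that $U$ and $A$ are defined over $\Qb$. Let $\mathbf H$ be the local system of rational Betti cohomology groups $H^1(A_u,\Q)$ on $U(\C)$, and let $G$ be the Zariski closure of its monodromy group. \emph{We assume that $G$ is connected}, as can be arranged by passing to a finite \'etale cover. Then $G$ is semisimple by~\cite[4.2.9]{D2}.

The Lie algebra of $G$ defines a local subsystem $\fg\subset\End\mathbf H$. The trace form is non-degenerate on $\fg$, and the simple ideals of $\fg_\C$ are pairwise orthogonal. These ideals are pairwise non-isomorphic irreducible representations of $G_\C$. Hence $E=\End_G(\fg)$ is a product of number fields, and the simple ideals are indexed by $\Sigma=\Hom(E,\Qb)$:
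$$\fg_\C=\bigoplus_{\tau\in\Sigma}\fg_\tau .$$
We let $E$ act on $\End\mathbf H=\fg\oplus\fg^\perp$, by zero on the second summand. The idempotent $e_\tau\in E\otimes\Qb$ belonging to $\tau$ is then the orthogonal projection onto $\fg_\tau$. Note that $(1\otimes\sigma)e_\tau=e_{\sigma\circ\tau}$ for $\sigma\in\Gal(\Qb/\Q)$.

\begin{lemma}\label{lem:hodge}
The elements of $E$ are Hodge tensors at every point of $U(\C)$. The corresponding flat endomorphisms of $\End H$ are defined over $\Qb$.
\end{lemma}

\begin{proof}
By the Theorem of the Fixed Part~\cite[\S4.1]{D2}, the $G$-invariant tensors at a point $u$ form Hodge substructures. Since $G$ is reductive, it is the pointwise stabiliser of these tensors. The Deligne torus at $u$ therefore normalises $G$, as in~\cite{A1}. Being connected, it preserves each $\fg_\tau$. It also preserves the trace form, so it commutes with $E$.

If $u\in U(\Qb)$, then the de Rham component at $u$ of an element of $E$ is defined over $\Qb$, because Hodge tensors on abelian varieties are absolutely Hodge~\cite{D4}. The space of flat sections has a $\Qb$-structure, and evaluation at $u$ is injective and defined over $\Qb$. The second assertion follows.
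\end{proof}

In particular we may view each $\fg_\tau$ as a flat subbundle of $\End H$ over $\Qb$, and $e_\tau$ acts on $(\End H)/\Fil^0$.

\begin{lemma}\label{lem:higgs}
Let $\xi$ be a tangent vector at $u\in U(\C)$ such that $e_\tau\theta(\xi)=0$. Then the derivative of the Hodge filtration of $\fg_\tau$ in the direction $\xi$ is zero.
\end{lemma}

\begin{proof}
Use the Hodge decomposition to identify $\End H_u$ with its associated graded space, and $\theta(\xi)$ with an element $x$ of type $(-1,1)$. The derivative of the Hodge filtration of $\End H$ is $[x,\,\cdot\,]$. This preserves $\fg_\tau$, since $e_\tau$ is flat and respects the filtration. By hypothesis $x$ is orthogonal to $\fg_\tau$, so for $y,z\in\fg_\tau$ we have
$$\tr([x,y]z)=\tr(x[y,z])=0.$$
The trace form is non-degenerate on $\fg_\tau$, so $[x,y]=0$.
\end{proof}

\subsection{The action of Frobenius on the factors}
We shall use the following consequence of the theorem of Blasius and Wintenberger~\cite{Bl}. Let $A_0$ be an abelian variety over a number field $k$, and let $t$ be a rational Hodge tensor of weight zero on $A_0$ whose de Rham component is defined over $k$. Then for almost all places $v$ of $k$, this component is fixed by the semilinear crystalline Frobenius at $v$.

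Fix $u\in U(\Qb)$. Choose a finite Galois extension $k/\Q$ which contains every $\tau(E)$, and over which $U$, $A$, $u$ and the action of $E$ are defined. All of these have reductions at almost all places $v$ of $k$. For such $v$, write $\bar u$ for the reduction of $u$ and $\sigma_v\in\Gal(k/\Q)$ for the Frobenius element. By $p$-linearity, the value of $\psi_H(\partial)$ at $\bar u$ depends only on the value $\xi$ of $\partial$ there, and we denote it by $\psi_H(\xi)$.

\begin{proposition}\label{prop:shift}
For almost all $v$, the following holds for every $\tau\in\Sigma$ and every tangent vector $\xi$ at $\bar u$:
$$e_{\sigma_v\circ\tau}\,\psi_H(\xi)=0\quad\Longleftrightarrow\quad e_\tau\,\theta(\xi)=0 .$$
\end{proposition}

\begin{proof}
We may assume that $v$ is unramified over $p$ and that the $e_\tau$ are integral at $v$. Then $D=H_u\otimes\cO_{k_v}$ is the first crystalline cohomology of $A_{\bar u}$. The formula $x\mapsto\sF\circ\sigma_v^*x\circ\sV$ defines a $\sigma_v$-semilinear endomorphism $\widetilde\Phi$ of $\End D$ lifting $\Phi$.

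Since $\sV=p\sF^{-1}$, the map $\widetilde\Phi$ is $p$ times the crystalline Frobenius of $\End D$. By Lemma~\ref{lem:hodge} and the theorem just recalled, applied to a basis of $E$, it commutes with $E$ for almost all $v$. By semilinearity, $\widetilde\Phi\circ e_\tau=e_{\sigma_v\circ\tau}\circ\widetilde\Phi$. Lemma~\ref{lem:katz} now gives
$$e_{\sigma_v\circ\tau}\,\psi_H(\xi)=-\Phi(e_\tau\theta(\xi)),$$
and $\Phi$ is injective on $(\End H_{\bar u})/\Fil^0$.
\end{proof}

\section{Algebraicity of the leaves}\label{s:main}

In this section we prove Theorem~\ref{A}. We begin with a form of Grothendieck's conjecture in which the $p$-curvature is constrained only in certain directions.

\subsection{The $p$-curvature along a distribution}
We keep the notation and assumptions of \S\ref{ss:factors}.

\begin{theorem}\label{thm:partial}
Let $M$ be a flat subbundle of a tensor bundle of $A$, and let $\cF\subset T_U$ be a subbundle, both defined over $\Qb$. Let $\cP$ be a set of primes of density one. Suppose that, at almost all places above $\cP$ of a number field of definition, $\psi_M(\partial)$ is scalar for every local section $\partial$ of the reduction of $\cF$.

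Let $\cL\subset U(\C)$ be a connected immersed complex submanifold tangent to $\cF$, and let $Y$ be the smooth locus of its Zariski closure. Then $M|_Y$ has finite monodromy.
\end{theorem}

\begin{proof}
The fibres of $M$ are representations of $G_\C$. Let $S\subset\Sigma$ be the set of $\tau$ such that $\fg_\tau$ acts non-trivially on $M$, and let $S'$ be the set of Galois conjugates of elements of $S$.

We first show that if $\tau\in S$, then
\begin{equation}\label{eq:van}
e_\tau\psi_H(\partial)=0\quad\text{for $\partial\in\cF$}
\end{equation}
at almost all places above $\cP$. The action of $\fg_\tau$ on $M$ is a horizontal embedding $\fg_\tau\to\End M$, and $\fg_\tau=[\fg_\tau,\fg_\tau]$. Both facts persist at almost all places. Since $\psi_M(\partial)$ is scalar, $\psi_{\End M}(\partial)$ vanishes, and hence so does $\psi_{\fg_\tau}(\partial)$. In other words $\psi_H(\partial)$ commutes with $\fg_\tau$. For $y,z\in\fg_\tau$ we then have
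$$\tr(\psi_H(\partial)[y,z])=\tr([\psi_H(\partial),y]z)=0.$$
Thus $\psi_H(\partial)$ is orthogonal to $\fg_\tau$, which is \eqref{eq:van}.

Next we show that $e_{\tau'}\theta$ vanishes on $\cF$, in characteristic zero, for every $\tau'\in S'$. It is enough to check this on $\Qb$-rational vectors $\xi\in\cF_u$ at points $u\in U(\Qb)$. Choose $k$ as in Proposition~\ref{prop:shift}, large enough that $M$, $\cF$ and $\xi$ are defined over it, and choose $\sigma\in\Gal(k/\Q)$ with $\sigma\circ\tau'\in S$. As $\cP$ has density one, the Chebotarev Density Theorem provides infinitely many places $v$ above $\cP$ with $\sigma_v=\sigma$. By \eqref{eq:van} and Proposition~\ref{prop:shift}, the vector $e_{\tau'}\theta(\xi)$ reduces to zero at almost all of these. It is therefore zero.

Since $S'$ is Galois stable, $\bigoplus_{\tau\in S'}\fg_\tau$ is the complexification of a rational local subsystem $\fg'\subset\fg$. By Lemma~\ref{lem:hodge}, $\fg'$ is a subvariation of Hodge structure of $\End\mathbf H$, so it inherits a polarisation and a lattice. Its period map is constant on $\cL$ by Lemma~\ref{lem:higgs}. The period map of a polarised integral variation of Hodge structure is the composite of an algebraic morphism and a closed analytic immersion~\cite[Thm.~1.1]{BBT}. Its fibres are thus Zariski closed, and it is constant on $Y$. The monodromy of $\fg'|_Y$ then preserves both a lattice and a positive definite Hodge metric, so it is finite.

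Finally, the kernel of the action of $G$ on $\fg'$ has complexified Lie algebra $\bigoplus_{\tau\notin S'}\fg_\tau$, which acts trivially on $M$. This kernel therefore acts on $M$ through a finite group, and the monodromy of $M|_Y$ is finite.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $\cF$ be a foliation of abelian type, and let $\cP$ be a set of primes of density one. If $\cF$ is $p$-closed for $p\in\cP$, then it is algebraically integrable.
\end{theorem}

\begin{proof}
We may assume that $\cF=\cF_W$, where $W$ is a subbundle of a tensor bundle $V$ of an abelian scheme $A\to U$.

Suppose first that $U$, $A$ and $W$ are defined over $\Qb$. We will show that all leaves in a dense open subset defined over $\Qb$ are algebraic. We may assume that $G$ is connected and, replacing $W$ by its top exterior power, that $W$ has rank one. Let $M\subset V$ be the smallest flat subbundle containing $W$. After shrinking $U$, the second fundamental form of $W$ has constant rank, and $M$ has a basis consisting of iterated derivatives of a generator of $W$. Both conditions persist at almost all places. By Lemma~\ref{lem:crit}, the pair $(M,\cF)$ then satisfies the hypothesis of Theorem~\ref{thm:partial}.

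Let $\cL$ be a leaf, and let $Y$ be the smooth locus of its Zariski closure. By Theorem~\ref{thm:partial}, the flat bundle $M$ is algebraically trivial on a connected finite \'etale cover $Y'\to Y$. The line $W\subset M$ then defines a morphism from $Y'$ to a projective space. This morphism is constant on any lift of a small open ball in $\cL\cap Y$. Such a lift is Zariski dense in $Y'$, so the morphism is constant. Hence $T_Y\subset\cF|_Y$, so $\dim Y\le\dim\cL$ and $\cL$ is algebraic.

In general, choose a model $(\mathcal U,\mathcal A,\mathcal W\subset\mathcal V)$ over a ring $R=\Z[r_1,\dots,r_m]\subset\C$, as in \S\ref{ss:conv}. Let $k$ be the algebraic closure of $\Q$ in the fraction field of $R$. After localising, we may assume that $R$ is smooth over some $\cO_k[1/N]$, that $\mathcal U$ is smooth over $R$ with geometrically irreducible fibres, and that the relative second fundamental form of $\mathcal W$ has constant rank. Write $\mathcal G\subset T_{\mathcal U/R}$ for its kernel.

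Now regard $\mathcal U$ as a scheme over $\cO_k[1/N]$, and give $\mathcal V$ the Gauss--Manin connection relative to this smaller base. If $L\subset\cO^{m+1}$ is the line spanned by $(1,r_1,\dots,r_m)$, then $\cF_L=T_{\mathcal U/R}$, and so $\mathcal G=\cF_{\mathcal W\oplus L}$. The reduction of $\mathcal G$ at a place of $k$ above $p\in\cP$ is $p$-closed. Indeed the $p$th power of an $R$-linear derivation is $R$-linear, and the vanishing of its class modulo $\mathcal G$ can be tested on the closed fibres over $R$.

The first part of the proof therefore applies to $\mathcal G$ on the variety $\mathcal U_{\Qb}$. The variety $U$ is the fibre of $\mathcal U_\C$ over a complex point lying above the generic point of $\operatorname{Spec}R$. It thus meets every dense open subset defined over $\Qb$, and the leaves of $\cF$ are leaves of $\mathcal G$. The theorem follows.
\end{proof}

\section{Foliations of codimension one}\label{s:one}

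We now deduce Theorem~\ref{B}. Two kinds of foliation have to be considered: those pulled back from quotients of polydiscs, and those defined by holomorphic forms.

\subsection{Quaternionic Shimura varieties}\label{ss:quat}
Let $B$ be a quaternion algebra over a totally real field $F$, split at the real places $\tau_1,\dots,\tau_n$ and at no other real place, with $n\ge1$. Let $\Gamma$ be an arithmetic subgroup of the group $B^1$ of elements of norm one. It acts on $\fH^n$, where $\fH$ is the upper half-plane. For $\Gamma$ torsion-free, let $V_i$ be the flat rank two bundle on $X_\Gamma=\Gamma\backslash\fH^n$ defined by $\tau_i$, and let $L_i\subset V_i$ be the line spanned by $(z_i,1)$. The $i$th \emph{tautological foliation} is $\cF_{L_i}=\ker dz_i$.

The next lemma goes back to Shimura (see~\cite[\S6]{D3}).

\begin{lemma}\label{lem:shimura}
After replacing $\Gamma$ by a subgroup of finite index, there is an abelian scheme $A\to X_\Gamma$ with an action of an order of $F$, whose eigenbundles $\omega_\tau\subset H_\tau$ have the following properties:
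\begin{itemize}
\item if $\tau=\tau_i$, then $(H_\tau,\nabla,\omega_\tau)$ is analytically isomorphic to $(V_i,\nabla,L_i)^{\oplus4}$;
\item if $\tau$ is any other real place of $F$, then $\omega_\tau$ is horizontal.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K/F$ be a CM extension and let $D=B\otimes_FK$. Let $*$ be the product of the main involution of $B$ and the conjugation of $K$. The group $\Gamma$ acts on $D$ by left multiplication and preserves a lattice.

For $z\in\fH^n$, we define a complex structure $J_z$ on $D\otimes\R\cong\prod_\tau B_\tau\otimes_\R\C$. At $\tau_i$ it is left multiplication by the element $j_{z_i}\in\mathrm{SL}_2(\R)$ giving the usual complex structure on $\R^2$ attached to $z_i$. At the other places it is multiplication by $1\otimes\sqrt{-1}$.

If $\delta^*=-\delta$, then $\mathrm{Tr}_{K/\Q}\mathrm{Trd}(x\delta y^*)$ is an alternating form, invariant under $B^1(\R)$ and under $J_z$. For a fixed $z$, it polarises $J_z$ when $\delta\in D\otimes\R$ has components $\pm j_{z_i}$ and $\pm1\otimes\sqrt{-1}$, with suitable signs. Positivity is an open condition, so we may take $\delta\in D$, and by invariance the form then polarises every $J_z$.

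We obtain a polarised integral variation of Hodge structure of weight $-1$, with an action of $F$, whose dual has the stated eigenbundles. Once $\Gamma$ acts trivially on the lattice mod $3$, this variation comes from an abelian scheme by Borel's theorem~\cite{Bor}.
\end{proof}

\begin{corollary}\label{cor:taut}
Let $\Gamma_0\subset\mathrm{PSL}_2(\R)^n$ be an irreducible lattice, with $n\ge2$. Any foliation obtained by pulling back a tautological foliation along a morphism $X\to\Gamma_0\backslash\fH^n$ is of abelian type.
\end{corollary}

\begin{proof}
By Margulis' Arithmeticity Theorem, $\Gamma_0\backslash\fH^n$ has a finite cover $X_\Gamma$ as in the lemma. Let $U$ be a smooth dense open subset of a reduced component of the fibre product of $X$ and $X_\Gamma$ which dominates $X$. The foliation on $U$ is $\ker dz_i$, and this is $\cF_W$ for the pull-back $W$ of $\omega_{\tau_i}\subset H$.
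\end{proof}

\subsection{Holomorphic forms}
Bost~\cite[Thm.~2.3]{Bo} proved that a Lie subalgebra of the Lie algebra of an algebraic group over a number field is algebraic if it is $p$-closed at almost all places. The results of this subsection are routine consequences of that theorem. We give the details because our base field is $\C$.

\begin{lemma}\label{lem:bost}
Let $\eta$ be a non-zero invariant form on a complex abelian variety $A$. If $\fh=\ker\eta\subset\Lie A$ is $p$-closed for almost all $p$, then $\fh$ is the Lie algebra of an abelian subvariety.
\end{lemma}

\begin{proof}
Up to isogeny we have $A=A_0\times\prod_iC_i^{m_i}$, where the $C_i$ are pairwise non-isogenous elliptic curves and $A_0$ has no elliptic factor. Choose a basis of invariant forms compatible with this product, using the same form on each copy of $C_i$. Take a model over $R$ such that all endomorphisms of $A$ are defined over $R$, and all non-zero coordinates of $\eta$ are units.

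By Bost's theorem, $\fh_s$ is algebraic for every homomorphism $s:R\to\Qb$. By~\cite[Cor.~1.5]{N}, there is such an $s_0$ for which $\End(A)\to\End(A_{s_0})$ is an isomorphism. Then $\fh_{s_0}=\Lie A'_{s_0}$ for an abelian subvariety $A'\subset A$ of codimension one.

The quotient map $A\to A/A'$ factors through a single $C^m=C_i^{m_i}$. So the coordinates of $\eta$ outside this factor vanish at $s_0$, and hence are zero. Let $(c_1,\dots,c_m)$ be the remaining coordinates, where we may assume that $c_1=1$.

For every $s$, the form $\eta_s$ is pulled back from an elliptic quotient of $C_s^m$. Hence $s(c_j)$ lies in the image of $\End(C_s)\otimes\Q$ in $\Qb$, and has degree at most two over $\Q$. If $c_j$ were transcendental, then $s(c_j)$ would take all but finitely many values in $\Qb$. Therefore $c_j$ is algebraic.

The coordinates $(1,c'_2,\dots,c'_m)$ of an equation for $\Lie A'$ lie in $\End(C)\otimes\Q$, so they too are algebraic elements of $R\otimes\Q$. The algebraic elements form a field, on which $s_0$ is injective. As $s_0(c_j)=s_0(c_j')$, we conclude that $\fh=\Lie A'$.
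\end{proof}

\begin{proposition}\label{prop:forms}
The conjecture holds for the foliation $\cF$ defined by a non-zero holomorphic $1$-form $\beta$ on a smooth complex projective variety $X$.
\end{proposition}

\begin{proof}
Suppose that $f\beta$ is holomorphic for some non-constant rational function $f$. Holomorphic forms are closed, so $df\wedge\beta=0$ and $f$ is a first integral of $\cF$.

Otherwise, write $\beta=\alpha^*\eta$, where $\alpha:X\to A$ is the Albanese map. The linear map $\eta'\mapsto\alpha^*\eta'\wedge\beta$ on invariant forms has kernel spanned by $\eta$. For a suitable model, the same holds on every closed fibre. On such a fibre, the Cartier operator $\mathcal C$ commutes with pull-back, preserves invariant forms, and satisfies
$$(\mathcal C\gamma)(\partial)^p=\gamma(\partial^p)-\partial^{p-1}(\gamma(\partial))$$
for closed $1$-forms $\gamma$ (see~\cite[\S7.1]{K2}).

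If $\cF$ is $p$-closed, this formula shows that $\alpha^*\mathcal C\eta=\mathcal C\beta$ vanishes on $\cF$. Hence $\mathcal C\eta$ is a multiple of $\eta$. The same formula, applied on $A$, then shows that $\ker\eta$ is $p$-closed. By Lemma~\ref{lem:bost}, $\ker\eta=\Lie A'$ for an abelian subvariety $A'$, and $X\to A/A'$ is a first integral of $\cF$.
\end{proof}

\subsection{Pseudo-effective conormal bundles}
Let $\cF$ be a codimension one foliation on a smooth complex projective variety $X$. Its conormal bundle is the invertible sheaf $N^*\subset\Omega^1_X$ of forms vanishing on $\cF$. Touzet~\cite{T} proved that if $N^*$ is pseudo-effective but no positive power of it has a non-zero section, then $\cF$ is the pull-back of a tautological foliation along a morphism $X\to\Gamma_0\backslash\fH^n$, where $\Gamma_0$ is an irreducible lattice and $n\ge2$.

\begin{theorem}\label{thm:psef}
If $N^*$ is pseudo-effective and $\cF$ is $p$-closed for almost all $p$, then $\cF$ is algebraically integrable.
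\end{theorem}

\begin{proof}
Suppose that $(N^*)^{\otimes m}$ has a non-zero section for some $m\ge1$. Extracting an $m$th root and resolving singularities, we obtain a generically finite map $\pi:X'\to X$ from a smooth projective variety such that $\pi^*N^*$ has a non-zero section. Its image in $\Omega^1_{X'}$ is a holomorphic form defining the pull-back of $\cF$, so Proposition~\ref{prop:forms} applies.

If there is no such $m$, then $\cF$ is of abelian type by Touzet's theorem and Corollary~\ref{cor:taut}, and Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Transversely projective foliations}
A codimension one foliation $\cF$ is \emph{transversely projective} if, on a dense open subset, it is the pull-back of the horizontal foliation of a flat algebraic $\mathbb P^1$-bundle $P$ by a section. Loray, Pereira and Touzet~\cite[Thm.~D]{LPT}, building on work of Corlette and Simpson~\cite{CS}, show that such a foliation on a projective manifold satisfies one of the following:
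\begin{enumerate}
\item after a generically finite pull-back, it is defined by a closed rational form;
\item it is the pull-back, by a rational map, of a Riccati foliation on a ruled surface;
\item $P$ has regular singularities, and its monodromy is pulled back from a Galois conjugate of a tautological representation on a polydisc Shimura orbifold.
\end{enumerate}

\begin{corollary}\label{cor:proj}
The conjecture holds for every transversely projective foliation which satisfies neither (1) nor (2).
\end{corollary}

\begin{proof}
We are in case (3). On a finite cover of the Shimura orbifold, the conjugates of the tautological local systems are summands of the first cohomology of an abelian scheme~\cite[\S9]{CS}. After a generically finite pull-back, the flat $\mathfrak{sl}_2$-bundle attached to $P$ thus has the same monodromy as a flat subbundle of $\End H$. Both are regular, so they are isomorphic~\cite{D1}. The section of $P$ defines a line $W$ of nilpotent elements in this bundle, and $\cF=\cF_W$. Now apply Theorem~\ref{thm:main}.
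\end{proof}

\section{Optimality of the density}\label{s:ex}

We close with the proof of Theorem~\ref{C}. The point is that the places at which a quaternion algebra is definite contribute nothing to the Kodaira--Spencer map, but still take part in the permutation induced by Frobenius.

\subsection{An example}
Let $a$ be prime to $N$ with $a\not\equiv\pm1\bmod N$, and let $F$ be the maximal real subfield of $\Q(\mu_N)$. Write $\sigma_b\in\Gal(F/\Q)$ for the element corresponding to $b\in(\Z/N)^\times/\{\pm1\}$. Fix a real place $\tau_2$ of $F$, and put $\tau_1=\tau_2\circ\sigma_a\ne\tau_2$.

Choose a quaternion \emph{division} algebra $B$ over $F$ which is split at $\tau_1$ and $\tau_2$ and at no other real place, and choose $\Gamma$ as in Lemma~\ref{lem:shimura}. Then $X=\Gamma\backslash\fH^2$ is a smooth projective surface, and $\cF=\ker dz_1$ is a non-singular foliation of abelian type on it.

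\begin{theorem}\label{thm:ex}
The foliation $\cF$ has no algebraic leaf. It has a model whose fibre at any closed point of residue characteristic $p$ is $p$-closed if and only if $p\not\equiv\pm a\bmod N$.
\end{theorem}

\begin{proof}
An algebraic leaf would be a compact quotient of some $\{z_1\}\times\fH$ by its stabiliser in $\Gamma$. Since $\tau_1$ is injective on $\Gamma$, this stabiliser embeds in $\mathrm{SO}_2(\R)$. It is thus abelian, and cannot be a cocompact Fuchsian group.

As $X$ is projective, the isomorphisms in Lemma~\ref{lem:shimura} are algebraic. Let $\partial$ be a local generator of $\cF$. We have the following properties:
\begin{itemize}
\item $H=\bigoplus_\tau H_\tau$ and $H_{\tau_1}\cong V_1^{\oplus4}$ as flat bundles;
\item the second fundamental form of $L_1\subset V_1$ is surjective, with kernel $\cF$;
\item $\theta(\partial):\omega_\tau\to H_\tau/\omega_\tau$ is an isomorphism for $\tau=\tau_2$, and is zero for $\tau\ne\tau_2$.
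\end{itemize}
Take a model over a ring $R$ for which these still hold. We may assume that $R$ contains the images of the order of $F$ acting on $A$, and that $2N$ and the discriminant of this order are invertible in $R$.

Consider a closed fibre of characteristic $p$. The $p$th power of the reduction of $\tau$ is the reduction of $\tau\circ\sigma_p$. So $\Fr^*(H_\tau)$ is the $(\tau\circ\sigma_p)$-eigenbundle of $\Fr^*H$. Since $\sF$ and $\sV$ commute with endomorphisms of $A$, Lemma~\ref{lem:katz} shows that $\psi_H(\partial)$ vanishes on $H_{\tau\circ\sigma_p}$ if and only if $\tau\ne\tau_2$. Therefore
$$\psi_{V_1}(\partial)=0\quad\Longleftrightarrow\quad\tau_1\ne\tau_2\circ\sigma_p\quad\Longleftrightarrow\quad p\not\equiv\pm a\bmod N.$$
The endomorphism $\psi_{V_1}(\partial)$ is nilpotent, so it is scalar only when it is zero. The theorem now follows from Lemma~\ref{lem:crit}, applied to $L_1\subset V_1$.
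\end{proof}

\begin{remark}
The primes at which $\cF$ is $p$-closed have density $1-2/\varphi(N)$. So there is no $\delta<1$ such that $p$-closedness for a set of primes of density greater than $\delta$ implies the existence of even one algebraic leaf.
\end{remark}

\begin{thebibliography}{99}

\bibitem{A1} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.

\bibitem{A2} Y.~Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, in: Geometric aspects of Dwork theory, de Gruyter, 2004, 55--112.

\bibitem{BBT} B.~Bakker, Y.~Brunebarbe and J.~Tsimerman, \emph{o-minimal GAGA and a conjecture of Griffiths}, Invent. Math. 232 (2023), 163--228.

\bibitem{Bl} D.~Blasius, \emph{A $p$-adic property of Hodge classes on abelian varieties}, in: Motives, Proc. Sympos. Pure Math. 55, Part 2, Amer. Math. Soc., 1994, 293--308.

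\bibitem{Bor} A.~Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem{Bo} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001), 161--221.

\bibitem{CS} K.~Corlette and C.~Simpson, \emph{On the classification of rank-two representations of quasiprojective fundamental groups}, Compos. Math. 144 (2008), 1271--1331.

\bibitem{D1} P.~Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{D2} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{D3} P.~Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, Exp. 389, Lecture Notes in Math. 244, Springer, 1971, 123--165.

\bibitem{D4} P.~Deligne, \emph{Hodge cycles on abelian varieties}, in: Hodge cycles, motives, and Shimura varieties, Lecture Notes in Math. 900, Springer, 1982, 9--100.

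\bibitem{EST} T.~Ekedahl, N.~I.~Shepherd-Barron and R.~L.~Taylor, \emph{A conjecture on the existence of compact leaves of algebraic foliations}, preprint, 1999.

\bibitem{GdS} E.~Z.~Goren and E.~de Shalit, \emph{Foliations on Shimura varieties in positive characteristic}, preprint, 2022.

\bibitem{K1} N.~M.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{K2} N.~M.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem{LL} Y.~H.~J.~Lam and D.~Litt, \emph{Algebraicity and integrality of solutions to differential equations}, preprint, 2025.

\bibitem{LPT} F.~Loray, J.~V.~Pereira and F.~Touzet, \emph{Representations of quasi-projective groups, flat connections and transversely projective foliations}, J. \'Ec. polytech. Math. 3 (2016), 263--308.

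\bibitem{N} R.~Noot, \emph{Abelian varieties---Galois representation and properties of ordinary reduction}, Compositio Math. 97 (1995), 161--171.

\bibitem{T} F.~Touzet, \emph{On the structure of codimension 1 foliations with pseudoeffective conormal bundle}, in: Foliation theory in algebraic geometry, Simons Symposia, Springer, 2016, 157--216.

\end{thebibliography}

\end{document}
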